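\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[left=3.25cm,right=3.25cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{maintheorem}{Main theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ocal}{\mathcal O}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Frac}{Frac}

\title[Hilbert's tenth problem for meromorphic functions]{Hilbert's tenth problem for non-archimedean meromorphic functions}
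\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Hilbert's tenth problem is unsolvable over the field of non-archimedean meromorphic functions in positive characteristic, with no predicate for vanishing. The same holds for meromorphic functions on the closed unit disc over $\mathbb C_p$, and for the fraction field of any Noetherian domain of positive characteristic and dimension at least two. All of this follows from the undecidability of the existence of rational points on \emph{projective} varieties over function fields of positive characteristic. To keep our unknowns from escaping to infinity, we confine them to the quotients $\sigma f/f$ of an Artin--Schreier extension, a set that Ketelsen, Ramello and Szewczyk use to define valuations.
\end{abstract}

\maketitle

\section{Introduction}

Since the negative solution of Hilbert's tenth problem over $\Z$, the same question has been asked for many rings and fields of functions. In positive characteristic, Denef settled it for polynomial rings \cite{Den79}, and Pheidas and Videla for $\F_q(t)$ \cite{Phe91,Vid94}. Eisentr\"ager and Shlapentokh treated function fields that do not contain $\overline{\F}_p$ \cite{ES17}. Very recently, Fehm obtained undecidability over $k(t)$ for every field $k$ of positive characteristic \cite{Feh26}; see also Pasten and Vidaux \cite{PV26} for global function fields.

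This paper concerns the analytic version of the question. For \emph{rings} of non-archimedean entire functions, the problem is unsolvable by work of Lipshitz and Pheidas in characteristic zero \cite{LP95}, and of Garcia-Fritz and Pasten in positive characteristic \cite{GP15}. For \emph{fields} of meromorphic functions, the known results need an extra predicate. This is so in Vidaux's theorem in characteristic zero \cite{Vid03}, and in the following one.

\begin{theorem}[Pasten \cite{Pas17}]\label{thm:pasten}
Let $\mathcal M$ be the field of meromorphic functions in a variable $t$ over a complete algebraically closed non-archimedean field of characteristic $p>2$. The first-order theory of $\mathcal M$ is undecidable. So is the solvability in $\mathcal M$ of systems that consist of polynomial equations over $\F_p[t]$ together with vanishing conditions.
\end{theorem}

To our knowledge, it has remained open whether the vanishing conditions can be dropped, that is, whether Hilbert's tenth problem itself is unsolvable over $\mathcal M$.

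\subsection{Our result}
We answer this question in every positive characteristic. The proof uses only the Gauss valuation of $\mathcal M$, so it applies to many other fields. By a \emph{function field} $E/k$ we mean one in a single variable over an algebraically closed field $k$.

\begin{maintheorem}
Let $p$ be a prime. In each of the following cases, no algorithm decides whether a system of polynomial equations with coefficients in the subring generated by $t$ has a solution in $F$:
\begin{enumerate}
\item $F$ has characteristic $p$ and carries a valuation whose residue field lies in a function field $E/k$ but not in $k$, and $t\in F$ is suitably chosen;
\item $F$ is the field of meromorphic functions in $t$ on the whole line over a complete non-archimedean field of characteristic $p$;
\item $F$ is the field of meromorphic functions in $t$ on the closed unit disc over a complete non-archimedean field of residue characteristic $p$;
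\item $F$ is the fraction field of a Noetherian domain of characteristic $p$ and Krull dimension at least two, and $t\in F$ is suitably chosen.
\end{enumerate}
\end{maintheorem}

\begin{remark}
Case 3 includes fields of characteristic zero, such as the meromorphic functions on the closed unit disc over $\mathbb C_p$. Case 4 includes $k((x,y))$ for every field $k$ of characteristic $p$; here Delon showed that the full first-order theory of $k[[x,y]]$ is undecidable \cite{Del81}. We do not settle the case of the whole line in characteristic zero.
\end{remark}

Undecidability of a residue field does not formally pass to the valued field, because solutions may have negative value. It does pass if the equations are homogeneous. The core of the paper is therefore the following theorem. Throughout, a \emph{projective variety} is the zero set of finitely many forms; it need not be smooth or irreducible.

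\begin{theorem}\label{thm:projective}
Let $E/k$ be a function field of characteristic $p$, and let $t\in E\setminus E^p$. There is an algorithm that attaches to each polynomial $f$ over $\Z$ a projective variety $X_f$, given by forms over $\F_p[t]$, such that the following are equivalent:
\begin{enumerate}
\item $f$ has a zero in the positive integers;
\item $X_f(\F_p(t))\neq\emptyset$;
\item $X_f(E)\neq\emptyset$.
\end{enumerate}
\end{theorem}

Already for $E=\overline{\F}_p(t)$ this goes beyond the undecidability result of \cite{Feh26}, which concerns affine varieties. Poonen \cite{Poo09} compares the affine and projective problems over global fields by means of Brauer--Manin obstructions. That route is closed here, as $E$ has trivial Brauer group.

Our starting point is an idea of Ketelsen, Ramello and Szewczyk \cite[Section 4]{KRS}. For a Galois extension of degree $p$ with generator $\sigma$, the set of quotients $\sigma f/f$ is described by the field operations alone, and yet its elements have tightly constrained values. They use this to define a henselian valuation from an extension with independent defect. We need only the elementary half of the idea, that the set is bounded whenever the valuation does not split. We then carry out the whole encoding of arithmetic inside this set.

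Several other ingredients are borrowed. Representing integers by powers of a unit of norm one goes back to Denef \cite{Den79}. Lemma~\ref{lem:frobenius} is a version of Pheidas's definition of Frobenius orbits \cite{Phe91}, with a counting argument of the kind used in \cite{ES17,Pas17,Daa25}, and the synchronization in Lemma~\ref{lem:sync} is standard in that literature. Obtaining multiplication from $\operatorname{lcm}(m,m+1)$ is due to J.~Robinson \cite{Rob49}. The new points are the digit test of Lemma~\ref{lem:digits}, and an encoding that has no rational points at infinity.

The remaining sections are as follows.
\begin{itemize}
\item Section~\ref{sec:prelim} collects notation and standard facts.
\item Section~\ref{sec:norm} studies the elements of norm one, and expresses Frobenius powers and a condition on digits by equations.
\item Section~\ref{sec:proj} builds the varieties $X_f$ and proves Theorem~\ref{thm:projective}.
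\item Section~\ref{sec:main} deduces the Main theorem.
\item Section~\ref{sec:examples} contains examples and open questions.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
For a valued field $(F,w)$, we write $\Ocal_w$ for the valuation ring and $Fw$ for the residue field. Let $C$ be a field that is complete for a non-trivial non-archimedean absolute value, with residue field $\kappa$. The Tate algebra $C\langle t\rangle$ consists of the power series whose coefficients tend to $0$. It is complete for the multiplicative Gauss norm $|\sum a_it^i|=\max|a_i|$.

The field of meromorphic functions on the closed unit disc is $\Frac C\langle t\rangle$. The Gauss norm induces a valuation on it with residue field $\kappa(t)$. The field of meromorphic functions on the line is the fraction field of the ring of everywhere convergent power series, and is a subfield of $\Frac C\langle t\rangle$.

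\subsection{Function fields}
Let $L/k$ be a function field of characteristic $p$ and genus $g$. For a place $P$, we write $v_P$ for the normalized valuation and $a(P)\in k\cup\{\infty\}$ for the value of $a\in L$. Every non-constant element is uniquely of the form $a^{p^e}$ with $a\notin L^p$. For such an $a$, let $\deg a=[L:k(a)]$, and let $e_P(a)$ be the ramification index of $P$ over $k(a)$. The Riemann--Hurwitz formula gives
\begin{equation}\label{eq:RH}
\sum_P\bigl(e_P(a)-1\bigr)\le 2g-2+2\deg a\le(2g+2)\deg a .
\end{equation}

\subsection{Diophantine equations}
\begin{fact}[Davis--Putnam--Robinson--Matiyasevich, see \cite{Mat93}]\label{fact:dprm}
No algorithm decides whether a polynomial over $\Z$ has a zero in the positive integers.
\end{fact}

\begin{remark}\label{rem:normal}
An equation $f=0$ in positive integers can be effectively rewritten, using more variables, as a conjunction of statements of the forms
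\[
m=1,\qquad m+n=l,\qquad l=m(m+1).
\]
Indeed, write $f=0$ as an equality of two non-zero polynomials with positive coefficients, name all intermediate sums and products, and use that $l=mn$ holds if and only if $(m+n)(m+n+1)=m(m+1)+n(n+1)+l+l$.
\end{remark}

\section{Elements of norm one}\label{sec:norm}

\subsection{A model case}
The following observation is not needed later, but it explains the construction. Let $(F,w)$ be a valued field of characteristic $p$, and let $t\in\Ocal_w$ have a residue that is not of the form $y^p-y$. Adjoin a root $\theta$ of $X^p-X-t$, and let $\sigma\theta=\theta+1$. The valuation $w$ has a unique extension to $F(\theta)$, so every quotient $\sigma f/f$ is a unit. By Hilbert's Theorem 90, these quotients are the solutions of the single equation $\Nm(x)=1$. That equation does not mention $w$. Nevertheless, every unknown subjected to it has a well-defined non-zero residue.

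\subsection{The setting}\label{sub:setting}
Until the end of Subsection~\ref{sub:infinity}, $E/k$ is a function field of characteristic $p$, and $t\in E$ has a simple zero and a simple pole.

No element $y^p-y$ has a simple pole. Hence $L=E(\theta)$, with $\theta^p-\theta=t$, is cyclic of degree $p$ over $E$. Let $\sigma$ be the generator with $\sigma\theta=\theta+1$, and let $g$ be the genus of $L/k$. A simple zero of $t$ is unramified in $L$, and $t=\prod_{i\in\F_p}(\theta+i)$. So we may fix a place $P_0$ of $L$ with $v_{P_0}(\theta)=1$.

Fix a power $Q=p^r\ge 6g+10$ and an element $c_0\in\F_Q\setminus\{0,1\}$. We regard $\F_Q$ as a subfield of $k$. All the results below hold for every choice of this embedding. Put
\[
R=\F_Q(\theta),\qquad \tau=\frac1\theta,\qquad \varepsilon=\frac{\sigma\theta}{\theta}=1+\tau,\qquad \eta=\frac{\sigma(\theta-c_0)}{\theta-c_0},
\]
and
\[
T=\{\sigma f/f\mid f\in L^\times\}=\{x\in L\mid \Nm(x)=1\},\qquad \Nm(x)=\prod_{i<p}\sigma^ix .
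\]

\begin{lemma}\label{lem:T}
We have $T\cap k=\{1\}$, and the group $T$ is torsion-free. The elements $\varepsilon,\eta\in T\cap R$ are multiplicatively independent, and $v_{P_0}(\varepsilon)=-1$.
\end{lemma}
\begin{proof}
If $a\in T\cap k$, then $a^p=\Nm(a)=1$, so $a=1$. All roots of unity lie in $k$, so $T$ is torsion-free. Independence follows from $v_{P_0}(\varepsilon)=-1$, $v_{P_0}(\eta)=0$ and $\eta\ne1$.
\end{proof}

We embed $T$ in the $\Q$-vector space $T\otimes\Q$, written multiplicatively. Thus $a^q$ makes sense for $a\in T$ and $q\in\Q$.

\subsection{Frobenius powers}
For $a,b\in T$, let $\rho(a,b)$ be the condition
\[
\frac1{a-c}-\frac1{b-c}\in\{y^Q-y\mid y\in L\}\qquad\text{for all }c\in\F_Q\setminus\{1\}.
\]
The denominators are non-zero by Lemma~\ref{lem:T}.

\begin{lemma}\label{lem:frobenius}
For $a,b\in T$, the condition $\rho(a,b)$ holds if and only if $b=a^{Q^m}$ for some $m\in\Z$. If it holds and $a,b\in R$, then the witnesses $y$ can be taken in $R$.
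\end{lemma}
\begin{proof}
For $x\in L\setminus\{c\}$ and $m\ge0$, put $y=\sum_{e<m}(x-c)^{-Q^e}$. Since $c^Q=c$, we have
\begin{equation}\label{eq:telescope}
\frac1{x^{Q^m}-c}-\frac1{x-c}=y^Q-y .
\end{equation}
As $\rho$ is symmetric, this gives one implication and the last assertion.

Conversely, assume $\rho(a,b)$. If $a=b=1$, we are done. Otherwise, by \eqref{eq:telescope}, we may extract $Q$-th roots of the non-constant elements among $a,b$ for as long as possible. After exchanging $a$ and $b$ if necessary, we then have $a=a_0^{p^i}$ with $a_0\notin L^p$ and $i<r$. Moreover, either $b=1$, or $b=b_0^{p^j}$ with $b_0\notin L^p$, $j<r$ and $\deg b_0\le\deg a_0$. It suffices to show that now $a=b$.

Put $n=\deg a_0$ and $\delta=2g+2$. The places with $a(P)\in\F_Q\setminus\{1\}$ are those with $a_0(P)\in\F_Q\setminus\{1\}$, so their indices $e_P(a_0)$ sum to $(Q-1)n$. A ramified place has $e_P\le2(e_P-1)$. By \eqref{eq:RH}, the ramified places therefore contribute at most $2\delta n$ to this sum. Discard them. If $b\neq1$, discard also the at most $\delta n$ places where $b_0$ ramifies. The remaining set $S$ satisfies
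\[
|S|\ge(Q-1-3\delta)n\ge3n .
\]

Let $P\in S$ and $c=a(P)$. Then $1/(a-c)$ has a pole of order $p^i<Q$ at $P$. A pole of an element $y^Q-y$ has order at least $Q$. Hence $1/(b-c)$ must also have a pole of order exactly $p^i$ at $P$. It follows that $b\ne1$, that $b(P)=c$, and that $j=i$. Consequently $a_0(P)=b_0(P)$.

So $a_0-b_0$ has at least $3n$ zeros, but at most $2n$ poles counted with multiplicity. Thus $a_0=b_0$, and $a=b$.
\end{proof}

The pair $(\varepsilon^{Q^m},\eta^{Q^m})$ will be called the \emph{code} of $m\geq 0$. Different integers have different codes. For $s,s',x,x_1\in T$, let $\Phi(s,s';x,x_1)$ be the conjunction
\[
\rho(x,x_1)\wedge\rho(\varepsilon x,sx_1)\wedge\rho(\eta x,s'x_1).
\]

\begin{lemma}\label{lem:sync}
Let $s,s',x,x_1\in T$.
\begin{enumerate}
\item The pair $(s,s')$ is a code if and only if $\rho(\varepsilon,s)\wedge\rho(\eta,s')\wedge\rho(\varepsilon\eta,ss')$.
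\item If $(s,s')$ is the code of $m$, then $\Phi(s,s';x,x_1)$ holds if and only if $x_1=x^{Q^m}$.
\end{enumerate}
\end{lemma}
\begin{proof}
In both parts, Lemma~\ref{lem:frobenius} shows that the stated $\rho$-conditions hold for the intended values. We prove the converses.

(1) We have $s=\varepsilon^{q_1}$, $s'=\eta^{q_2}$ and $ss'=(\varepsilon\eta)^{q_3}$ with $q_1,q_2,q_3\in Q^{\Z}$. By independence, $q_1=q_2=q_3$. Since $v_{P_0}(s)=-q_1$ is an integer, $q_1=Q^m$ with $m\ge0$.

(2) We have $x_1=x^{q_1}$ with $q_1\in Q^\Z$, which settles the case $x=1$. Otherwise $x$ is independent of $\varepsilon$ or of $\eta$; say of $\varepsilon$. From $\varepsilon^{Q^m}x^{q_1}=(\varepsilon x)^{q_2}$ we get $Q^m=q_2=q_1$.
\end{proof}

\subsection{Digits}
Consider the additive subgroup
\[
W=\{y^Q-y+\tau z^Q\mid y,z\in L\}
\]
of $L$. If $y,z\neq0$, then $v_{P_0}(y^Q)\equiv0$ and $v_{P_0}(\tau z^Q)\equiv-1$ modulo $Q$. Hence, for all $y,z\in L$,
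\begin{equation}\label{eq:anisotropic}
v_{P_0}(y^Q+\tau z^Q)=\min\{v_{P_0}(y^Q),v_{P_0}(\tau z^Q)\}.
\end{equation}

\begin{lemma}\label{lem:digits}
Let $N=\sum_{i<l}d_iQ^i$ with all $d_i\in\{0,1,2\}$. Then $\varepsilon^N-1\in W$ if and only if no $d_i$ equals $2$. In that case the witnesses $y,z$ can be taken in $R$.
\end{lemma}
\begin{proof}
Let $W_0\subseteq W$ be the subgroup obtained by restricting $y,z$ to $R$. For $f\in R$, we have $f^Q\equiv f$ and $\tau f^Q\equiv0$ modulo $W_0$.

Put $N_i=\sum_{i\le j<l}d_jQ^{j-i}$ and $f_i=\varepsilon^{N_i}=(1+\tau)^{N_i}$. Then $f_0=\varepsilon^N$, $f_l=1$ and $f_i=(1+\tau)^{d_i}f_{i+1}^Q$. Modulo $W_0$, this gives
\[
f_i\equiv\begin{cases}f_{i+1}&\text{if }d_i\le1,\\ f_{i+1}+\tau^2f_{i+1}^Q&\text{if }d_i=2.\end{cases}
\]
Summing over $i$, we obtain
\[
\varepsilon^N-1\equiv\tau^2h^Q\pmod{W_0},\qquad h=\sum_{d_i=2}f_{i+1}.
\]
If no digit equals $2$, then $h=0$ and we are done.

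Suppose that some digit equals $2$. The summand $f_{i+1}$ of $h$ is a polynomial in $\tau$ of degree $N_{i+1}$. These degrees are distinct, because $N_{i+1}\ge N_j>N_{j+1}$ whenever $i<j$ and $d_j=2$. So $h$ is a non-zero polynomial in $\tau$, and $\tau^2h^Q$ has a pole at $P_0$ of order congruent to $2$ modulo $Q$.

No element $y^Q-y+\tau z^Q$ has such a pole. To see this, let $\mu$ be the minimum in \eqref{eq:anisotropic}. If $\mu\ge0$, the element has no pole at $P_0$. If $\mu<0$, then $v_{P_0}(y)\ge\mu/Q>\mu$, so the pole has order $-\mu$, which is congruent to $0$ or $1$ modulo $Q$. Hence $\varepsilon^N-1\notin W$.
\end{proof}

\section{Projective varieties}\label{sec:proj}

\subsection{Encoding arithmetic}
We now turn the conditions of Section~\ref{sec:norm} into equations with coefficients in $R$.

\begin{definition}\label{def:admissible}
An \emph{admissible system} has finitely many \emph{unit unknowns}. A \emph{monomial} is a product of unit unknowns and of copies of $\varepsilon$ and $\eta$. The system consists of:
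\begin{enumerate}
\item the equation $\Nm(x)=1$, for each unit unknown $x$;
\item finitely many equations $a=b$ between monomials;
\item finitely many conditions $\rho(a,b)$ on monomials, each written as
\[
(a-c)\alpha=1,\qquad(b-c)\beta=1,\qquad y^Q-y=\alpha-\beta,
\]
with new unknowns $\alpha,\beta,y$ for each $c\in\F_Q\setminus\{1\}$;
\item finitely many conditions $a-1\in W$ on monomials, each written as $y^Q-y+\tau z^Q=a-1$, with new unknowns $y,z$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:encoding}
From a polynomial $f$ over $\Z$ one can compute an admissible system $\Sigma_f$ with the following properties. If $f$ has a zero in the positive integers, then $\Sigma_f$ has a solution in $R$. If $\Sigma_f$ has a solution in $L$, then $f$ has a zero in the positive integers.
\end{proposition}
\begin{proof}
Rewrite $f=0$ as in Remark~\ref{rem:normal}. For each integer variable $m$, take two unit unknowns, impose on them the conditions of Lemma~\ref{lem:sync}(1), and let $s_m,s_m'$ be their $Q$-th powers. Then $(s_m,s_m')$ ranges exactly over the codes of the positive integers. We translate the three kinds of statement.

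The statement $m=1$ becomes $s_m=\varepsilon^Q$. By Lemma~\ref{lem:sync}(2), the statement $m+n=l$ is expressed by $\Phi(s_n,s_n';s_m,s_l)$.

For the statement $l=m(m+1)$, take new unit unknowns $x,x_1,\tilde x,\tilde x_1,u$ and impose
\begin{align}
&\Phi(s_m,s_m';x,x_1), && \varepsilon x_1=s_l\,x,\label{eq:comb1}\\
&\Phi(s_m^Q,(s_m')^Q;\tilde x,\tilde x_1), && \varepsilon\tilde x_1=s_l\,\tilde x,\label{eq:comb2}\\
&\varepsilon u=x\tilde x, && u-1\in W.\label{eq:test}
\end{align}
Line \eqref{eq:comb1} says that $x_1=x^{Q^m}$ and $x^{Q^m-1}=\varepsilon^{Q^l-1}$. Applying $v_{P_0}$ shows that $Q^m-1$ must divide $Q^l-1$, that is, $m\mid l$. As $T$ is torsion-free, \eqref{eq:comb1} is solvable exactly when $m\mid l$, and then
\[
x=\varepsilon^M,\qquad M=\frac{Q^l-1}{Q^m-1}=\sum_{0\le i<l,\ m\mid i}Q^i .
\]
In the same way, \eqref{eq:comb2} is solvable exactly when $m+1\mid l$, and then $\tilde x=\varepsilon^{\tilde M}$, where $\tilde M$ is the corresponding sum for $m+1$.

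Assume that both divisibilities hold, so that $m(m+1)\mid l$. Then $u=\varepsilon^N$ with $N=M+\tilde M-1$. In base $Q$, the digit of $N$ in position $0$ is $1$. For $0<i<l$, the digit in position $i$ is $2$ if $m(m+1)\mid i$, and is at most $1$ otherwise. By Lemma~\ref{lem:digits}, $u-1\in W$ holds if and only if $m(m+1)$ has no multiple strictly between $0$ and $l$. Since $l\ge1$, this means $l=m(m+1)$.

Let $\Sigma_f$ consist of all these conditions. We have shown that a solution in $L$ yields a zero of $f$. Conversely, a zero of $f$ yields values of the unit unknowns that are powers of $\varepsilon$ or $\eta$. The other unknowns can then be taken in $R$, by Lemmas~\ref{lem:frobenius} and~\ref{lem:digits}.
\end{proof}

\subsection{Points at infinity}\label{sub:infinity}
The field $R$ has degree $pr$ over $\F_p(t)$, and $\sigma$ is $\F_p(t)$-linear. So an admissible system makes sense in the algebra
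\begin{equation}\label{eq:product}
R_E=R\otimes_{\F_p(t)}E\;\cong\;\F_Q\otimes_{\F_p}L\;\cong\prod_{\F_Q\hookrightarrow k}L ,
\end{equation}
where $\sigma$ acts on each factor separately. Projecting a solution in $R_E$ to one factor gives a solution in $L$, for the corresponding embedding of $\F_Q$.

\begin{proposition}\label{prop:compact}
From an admissible system $\Sigma$ one can compute a projective variety $X$, given by forms over $\F_p[t]$, with the following properties. If $\Sigma$ has a solution in $R$, then $X(\F_p(t))\ne\emptyset$. If $X(E)\ne\emptyset$, then $\Sigma$ has a solution in $R_E$.
\end{proposition}
\begin{proof}
Divide the unknowns into \emph{blocks}. Each pair $(y,z)$ from Definition~\ref{def:admissible}(4) is one block, and every other unknown is a block by itself. Fix a basis of $R$ over $\F_p(t)$, so that each unknown has $pr$ scalar coordinates. Give each block one more scalar variable $U$. The block then provides homogeneous coordinates on $\PP^{pr}$ or $\PP^{2pr}$.

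Homogenize each equation separately in each block, using that block's variable $U$. Then expand the equations in the chosen basis. This defines a closed subset $X$ of a product of projective spaces over $\F_p(t)$. The Segre embedding and clearing denominators present $X$ by forms over $\F_p[t]$. All of this is effective.

The points of $X$ at which every $U$ is non-zero correspond to the solutions of $\Sigma$. This proves the first assertion. For the second, we show that every $U$ is non-zero at every point of $X(E)$. We go through the blocks in order. In each case we show that $U=0$ would force the unknowns of the block to vanish in each factor of \eqref{eq:product}. All homogeneous coordinates of the block would then be zero, which is impossible. Once a block has been treated, we normalize its $U$ to $1$.

\textbf{Step 1:} a unit unknown $x$. The equation is $\Nm(x)=U^p$. If $U=0$, then $\Nm(x)=0$ in each factor $L$, so $x=0$. After this step, every monomial takes a value in $T$ in each factor.

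\textbf{Step 2:} an unknown $\alpha$ or $\beta$. The equation for $\alpha$ now reads $(a-c)\alpha=U$, with $a$ a monomial and $c\in\F_Q\setminus\{1\}$. By Lemma~\ref{lem:T}, $a-c$ is non-zero in each factor. So $U=0$ gives $\alpha=0$. The same argument applies to $\beta$.

\textbf{Step 3:} an unknown $y$ from Definition~\ref{def:admissible}(3). The equation now reads $y^Q-yU^{Q-1}=(\alpha-\beta)U^Q$. So $U=0$ gives $y=0$.

\textbf{Step 4:} a pair $(y,z)$. The equation now reads $y^Q-yU^{Q-1}+\tau z^Q=(a-1)U^Q$. If $U=0$, then $y^Q+\tau z^Q=0$ in each factor, and \eqref{eq:anisotropic} gives $y=z=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:projective}}
Suppose first that $t$ has a simple zero and a simple pole. Let $X_f$ be the variety attached to $\Sigma_f$ by Proposition~\ref{prop:compact}. Propositions~\ref{prop:encoding} and~\ref{prop:compact} give $(1)\Rightarrow(2)$ and $(3)\Rightarrow(1)$, and $(2)\Rightarrow(3)$ is trivial.

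Now let $t\in E\setminus E^p$ be arbitrary. Then $E/k(t)$ is finite and separable, so it has finitely many branch points. Choose $c_1,c_2\in\overline{\F}_p$ that are not branch points and are not conjugate over $\F_p$. Let $\pi_1,\pi_2$ be their minimal polynomials. The element $t_1=\pi_1(t)/\pi_2(t)$ has a simple zero at each place where $t=c_1$, and a simple pole at each place where $t=c_2$. Apply the first case to $t_1$, and regard the resulting varieties as varieties over $\F_p(t)$. Since $\F_p(t_1)\subseteq\F_p(t)\subseteq E$, the three conditions are again equivalent. \qed

\begin{remark}\label{rem:rational}
If $E=k(t)$, then $L=k(\theta)$ has genus $0$, and any power $Q\ge10$ of $p$ will do. So the same varieties $X_f$ work for all $k$ of characteristic $p$.
\end{remark}

\section{Proof of the main theorem}\label{sec:main}

A projective variety in $\PP^n$ has an $F$-point if and only if one of its $n+1$ affine charts has one. By Fact~\ref{fact:dprm}, it therefore suffices in each case to show that $f$ has a zero in the positive integers if and only if $X_f(F)\neq\emptyset$. The one exception is case 3 in characteristic zero, where we replace $X_f$ by an auxiliary system.

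\begin{lemma}\label{lem:specialize}
Let $(F,w)$ be a valued field of characteristic $p$ with $Fw\subseteq E$, where $E/k$ is a function field. Let $t\in\Ocal_w$ have residue $\bar t\notin E^p$. Let $X_f$ be the varieties of Theorem~\ref{thm:projective} for $(E,\bar t)$, regarded over $F$ by identifying $\F_p[\bar t\,]$ with $\F_p[t]$. Then $X_f(F)\ne\emptyset$ if and only if $f$ has a zero in the positive integers.
\end{lemma}
\begin{proof}
The identification makes sense because $\bar t$ is transcendental over $\F_p$. If $f$ has such a zero, then $X_f$ has a point over $\F_p(t)\subseteq F$. Conversely, take a point of $X_f(F)$, divide by a coordinate of least value, and pass to residues. This gives a point of $X_f(E)$.
\end{proof}

\subsection{Equal characteristic}
\begin{proof}[Proof of case 1]
Replace $E$ by the compositum of $k$ and $Fw$. This is still a function field over $k$, since $Fw\not\subseteq k$. As $k$ is perfect and $E\ne E^p$, some element of $Fw$ lies outside $E^p$. Let $t$ be a lift of it, and apply Lemma~\ref{lem:specialize}.
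\end{proof}

\begin{proof}[Proof of case 2, and of case 3 in characteristic $p$]
In both cases $\F_p(t)\subseteq F\subseteq\Frac C\langle t\rangle$. The Gauss valuation has residue field inside $E=\overline\kappa(t)$, so Lemma~\ref{lem:specialize} applies to the variable $t$.
\end{proof}

\begin{proof}[Proof of case 4]
After localizing at a prime of height $d\ge2$, we may assume that $F=\Frac A$, with $A$ a Noetherian local domain of dimension $d$. Let $x_1,\dots,x_d\in A$ be a system of parameters. Let $B$ be the quotient of the completion $\hat A$ by a minimal prime, chosen so that $\dim B=d$. Non-zero elements of $A$ are not zero divisors in $\hat A$, so $A$ embeds in $B$.

By Cohen's structure theorem \cite[\S\S28--29]{Mats}, $B$ is finite over a power series subring $\kappa[[x_1,\dots,x_d]]$, where $\kappa$ is a coefficient field. The order valuation of this subring has residue field $\kappa(\xi_2,\dots,\xi_d)$, where the residues $\xi_i$ of $x_i/x_1$ are algebraically independent. Extend this valuation to $\Frac B$. The new residue field $\Lambda$ is finite over $\kappa(\xi_2,\dots,\xi_d)$.

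Let $k$ be the algebraic closure of $\kappa(\xi_3,\dots,\xi_d)$ in $\overline\Lambda$. Then $E=k\Lambda$ is a function field over $k$. The residue field of $F$ lies in $E$ and contains $\xi_2\notin k$. So case 1 applies.
\end{proof}

\subsection{Mixed characteristic}
It remains to treat $F=\Frac C\langle t\rangle$, where $C$ has characteristic $0$ and residue field $\kappa$ of characteristic $p$. Let $w$ be the real-valued Gauss valuation, normalized by $w(p)=1$. Here $\F_p(t)$ does not embed in $F$, so we work with congruences. To express them we use the following set, in the spirit of J.~Robinson's definition of $\Z_p$ in $\Q_p$:
\[
D=\{z\in F\mid z(1-t\xi^2)=\xi\ \text{ for some }\xi\in F\}.
\]

\begin{lemma}\label{lem:D}
We have $p\Z[t]\subseteq D\subseteq\Ocal_w$.
\end{lemma}
\begin{proof}
If $z\in p\Z[t]$, then $\xi\mapsto z-tz\xi^2$ is a contraction of the closed unit ball of $C\langle t\rangle$. Its fixed point shows that $z\in D$.

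Since $t$ is not a square in $\kappa(t)$, we have $w(1-t\xi^2)=\min\{0,2w(\xi)\}$ for all $\xi\in F$. So if $z\in D$ has witness $\xi$, then $w(z)=w(\xi)-\min\{0,2w(\xi)\}\ge0$.
\end{proof}

\begin{proof}[Proof of case 3 in characteristic zero]
Let $X_f\subseteq\PP^n$ be the variety of Theorem~\ref{thm:projective} for $E=\overline\kappa(t)$. Lift its defining forms to forms $G_j$ over $\Z[t]$, and let $d\ge1$ bound their degrees. In unknowns $x=(x_0,\dots,x_n)$ and $a_0,\dots,a_n$, consider the conditions
\begin{equation}\label{eq:mixed}
\frac{G_j(x)^2}{p}\in D,\qquad\frac{\bigl(1-\sum_ia_ix_i\bigr)^2}{p}\in D,\qquad p\,a_i^{3d}\in D,
\end{equation}
for all $i$ and $j$. With one more unknown for each condition, they form a system of polynomial equations over $\Z[t]$, computable from $f$. We claim that it is solvable in $F$ if and only if $f$ has a zero in the positive integers. By Fact~\ref{fact:dprm}, this finishes the proof.

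Suppose that $f$ has such a zero. Then $X_f$ has a point whose coordinates are coprime elements of $\F_p[t]$. Lift these coordinates, and the coefficients of a B\'ezout identity for them, to elements $x_i,a_i\in\Z[t]$. All the elements displayed in \eqref{eq:mixed} then lie in $p\Z[t]\subseteq D$.

Conversely, take a solution of \eqref{eq:mixed} in $F$. Lemma~\ref{lem:D} gives
\[
w(G_j(x))\ge\frac12,\qquad w\Bigl(\sum_ia_ix_i\Bigr)=0,\qquad w(a_i)\ge-\frac1{3d}.
\]
The last two statements show that a coordinate $x_h$ of least value has $w(x_h)\le1/(3d)$. Hence
\[
w\bigl(G_j(x/x_h)\bigr)=w(G_j(x))-(\deg G_j)\,w(x_h)\ge\frac12-\frac13>0 .
\]
The residue of $x/x_h$ is therefore a point of $X_f(\kappa(t))$. By Theorem~\ref{thm:projective}, $f$ has a zero in the positive integers.
\end{proof}

\section{Examples and questions}\label{sec:examples}

\begin{example}
Let $k$ be any field of characteristic $p$. The order valuation on $k((x,y))$ has residue field $k(t)$, where $t=y/x$. By Lemma~\ref{lem:specialize}, Hilbert's tenth problem over $k((x,y))$ with coefficients in $\F_p[x,y]$ is unsolvable. Clearing denominators, we see that the existential theory of the ring $k[[x,y]]$, with constants for $x$ and $y$, is undecidable.

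The inequations introduced in this last step are essential. Over $\F_p[[x,y]]$, systems of equations alone are decidable: Artin approximation lets one enumerate the solvable systems, and compactness lets one enumerate the others.
\end{example}

\begin{example}
For a projective morphism to $\PP^1$ over $\overline{\F}_p$, sections correspond to rational points of the generic fibre. By Theorem~\ref{thm:projective}, no algorithm decides whether such a morphism has a section.
\end{example}

The varieties $X_f$ are built from many redundant equations, and we have no control over their singularities.

\begin{question}
Is the existence of a rational point still undecidable for smooth projective varieties over $\overline{\F}_p(t)$?
\end{question}

In characteristic zero, the closed disc enters only through the contraction in Lemma~\ref{lem:D}. The rest of the proof applies to any subfield of $\Frac C\langle t\rangle$ that contains $t$ and has a Diophantine subset lying between $p\Z[t]$ and the Gauss valuation ring. A positive answer to the next question would therefore settle the remaining case of the whole line over $\mathbb C_p$.

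\begin{question}
Does the field of meromorphic functions on the whole line over $\mathbb C_p$ have a subset, Diophantine with coefficients in $\Z[t]$, that contains $p\Z[t]$ and is contained in the Gauss valuation ring?
\end{question}

\end{document}
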